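# Partially localized solutions of Δu + f(u) = 0: symmetry holds with two non-decaying variables and fails with three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u(x,y)$ be a bounded positive solution of $\Delta u+f(u)=0$ on $\mathbb R^k\times\mathbb R^m$ that decays in $x$, uniformly in $y$. Farina, Malchiodi and Rizzi asked whether $u$ must be radially symmetric in $x$. We show that, for every $k\ge1$, the answer is yes if $m\le2$ and no if $m\ge3$. The counterexamples solve $\Delta u-u+u^p=0$ and are obtained by gluing chains of bumps along an infinite tree. The symmetry proof also shows that every connected, properly embedded surface of nonzero constant mean curvature in a slab of $\mathbb R^3$ has a mirror plane.

## 1. Introduction

We consider bounded solutions of
$$\Delta u+f(u)=0,\quad u>0\quad\text{in }\mathbb R^k\times\mathbb R^m,\qquad \lim_{|x|\to\infty}\sup_y u(x,y)=0, \tag{1.1}$$
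where
$$f\in C^1([0,\infty)),\qquad f(0)=0,\qquad f'\le0\ \text{ on some interval }(0,\varepsilon_0). \tag{1.2}$$
For $m=0$, every solution is radial about some point (Gidas–Ni–Nirenberg [GNN], Li–Ni [LN]). The main problem posed in [FMR] is whether, for $m\geq 1$, every solution has the form $u(|x-x_0|,y)$ and decreases in $|x-x_0|$.

**Previous results.** Farina, Malchiodi and Rizzi [FMR] proved this when $u$ is periodic in $y$. Under further hypotheses they also treated $k=1$ with $\nabla_yu\to0$ at infinity, and $m=1$ with $u\to0$ along a ray in the $y$-direction. For $m=1$ and special nonlinearities there are earlier results of Busca–Felmer [BF] and Gui–Malchiodi–Xu [GMX]. Poláčik and Valdebenito [PV] record that even for $m=1$ and $f'(0)<0$, symmetry is likely but "has not been proved in the full generality yet". I know of no earlier counterexample in any dimension.

**New results.** The first two theorems answer the question for all $k$ and $m$.

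**Theorem 1.** *Let $k\ge1$, $m\ge3$, and $f(u)=u^p-u$ with $1<p<\frac{k+5}{k+1}$. Then (1.1) has a bounded solution that is not symmetric about any hyperplane $\{x_1=\mathrm{const}\}$. The same holds for every $f\in C^{1,\alpha}_{\rm loc}([0,\infty))$ with $f(0)=0>f'(0)$ that has a nondegenerate ground state in $\mathbb R^{k+3}$.*

The range of $p$ contains all Sobolev-subcritical exponents of $\mathbb R^{k+m}$.

**Theorem 2.** *Let $k\ge1$, $m\le2$, and assume (1.2). Every bounded solution of (1.1) is radially symmetric and strictly radially decreasing in $x$ about a point $x_0$ independent of $y$.*

**Theorem 3.** *Let $\Sigma\subset\mathbb R^3$ be a connected, properly embedded surface of nonzero constant mean curvature lying between two parallel planes. Then $\Sigma$ is symmetric about a parallel plane, and each open half of $\Sigma$ is a graph over a subset of that plane.*

Theorem 3 was known for finite topology ([KKS]; see also [GK]). For bounded curvature, Meeks and Tinaglia [MT], using techniques of Ros and Rosenberg, proved the symmetry of some limit of translates of $\Sigma$. We assume nothing about topology, curvature or area growth.

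**Methods.** Theorem 1 starts from the idea of Santra and Wei [SW]. They attach a half-line of bumps to an extended solution. The chain transmits a force, the extended solution bends in response, and the reduced equations along the chain are solved by summation. In their setting the deflection grows linearly.

We attach chains to chains indefinitely, so that the transversal force is halved at each generation. If the lengths grow by a factor less than $2$, the total deflection is finite and nonzero. The resulting tree has many more than $R$ branches at distance $R$, and we show in Section 2 that it nevertheless fits in $\mathbb R^3$. Chains of bumps go back to Dancer [D] and Malchiodi [M], and gluing along balanced graphs to Kapouleas [Ka]; see also [AMPW]. Our use of conserved fluxes follows [KKS].

For Theorems 2 and 3 we prove a localized, infinitesimal form of Brock's continuous Steiner symmetrization [B]. We combine it with the logarithmic cutoff familiar from [BCN].

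Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2. A balanced tree in a slab

Our trees have a root, and their edges are segments or rays, oriented away from the root. For a point $X$ of the tree, $t(X)$ is $1$ plus the length of the path from the root to $X$. We write $x(\cdot)$ and $y(\cdot)$ for the two components of a vector.

**Proposition 4.** *There are a tree $\mathcal T\subset\mathbb R\times\mathbb R^3$, numbers $\gamma\in(0,1)$ and $q\in(1,2)$, and vectors $\tau_e$ pointing along the edges $e$, with the following properties.*

* **(T1)** *Each vertex has four edges, whose projections to $\mathbb R^3$ make pairwise obtuse angles. Edges have length at least $1$ and slope at most $1/100$.*
* **(T2)** *$\frac12\le|\tau_e|\le2$. At each vertex, the sum of the outgoing $\tau_e$ equals the incoming one. At the root this sum is zero.*
* **(T3)** *If $X,X'$ lie on edges with no common vertex, then $|y(X)-y(X')|\ge c\,t(X)^\gamma$. The path from the root to $X$ has at most $C(1+\log t(X))$ edges.*
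* **(T4)** *$|x(\tau_e)|\le C\,t(X)^{-q}$ for all $X\in e$, and $x(\tau_e)\ne0$ for some $e$.*

*Proof.* We first build the projection $\mathcal T_0\subset\mathbb R^3$. Put $\lambda=1.8$, $\mu=1.01$ and $\Lambda=1.9$, so that $\lambda\mu<0.96\,\Lambda$.

**Step 1: cones.** This step is related to Stein's tripod packings [S]. Let
$$v_0=(1,1,1),\quad v_1=(1,-1,-1),\quad v_2=(-1,1,-1),\quad v_3=(-1,-1,1).$$
Let $\mathbf e_n$ be the standard basis, indexed modulo $3$. Let $K_n$ be the convex cone of vectors $b$ whose two other coordinates have modulus at most $0.9\,b\cdot\mathbf e_n$, and put $K=\bigcup_n\pm K_n$.

For $s,s'\ge0$, the vector $sv_i-s'v_j$ has at least two coordinates of maximal modulus. No nonzero vector of $K$ does. By compactness and homogeneity, for $b\in K$,
$$|b+s\theta-s'\theta'|\ge c(|b|+s+s'),\qquad |b+(s-s')\theta'|\ge c(|b|+|s-s'|), \tag{2.1}$$
whenever $(\theta,\theta')$ is close enough to $\pm(v_i,v_j)$ with $i\ne j$.

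For a finite word $w=(w_0,w_1,\dots)$ of signs, put $a_w=\sum_j w_j\lambda^j\mathbf e_j$. Suppose $w,w'$ have the same length and differ for the last time at place $J$, with $w_J=+1$. Then
$$a_w-a_{w'}\in K_J,\qquad (a_w-a_{w'})\cdot\mathbf e_J\ge1. \tag{2.2}$$
Indeed, the $\mathbf e_J$-coordinate is at least $2\lambda^J(1-\frac1{\lambda^3-1})>1.58\lambda^J$. The other two have modulus at most $2\lambda^{J+2}/(\lambda^3-1)<1.35\lambda^J$.

**Step 2: the skeleton.** We choose $\eta$ small and then $R$ large, and set
$$R_n=R\Lambda^n,\qquad \eta_n=\eta(n+1)^{-2},\qquad r_n=\eta\,\eta_n,\qquad \beta_n=2^{-101n}/R.$$
Start from $O_0=0$. Join $O_n$ to $Q_n=O_n+R_n(v_1-v_2+v_3)$ by two directed paths:

* the *plus path*, with steps $R_nv_1,\ -R_nv_2,\ R_nv_3$;
* the *minus path*, with steps $R_nv_3,\ -R_nv_2,\ R_nv_1$.

Then join $Q_n$ to $O_{n+1}=Q_n-R_nv_0$.

Seen from any vertex, the adjacent segments have distinct directions, all in $\{v_i\}$ or all in $\{-v_i\}$. Attach an *ordinary ray* in each unused direction of that quadruple. At $Q_n$ attach two more rays: the *plus ray*, with direction $-v_1+\eta_n\mathbf e_n$, and the *minus ray*, with direction $-v_3-\eta_n\mathbf e_n$. The six vertices from $O_n$ to $Q_n$, and the edges starting at them, form *stage $n$*.

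Now move each vertex of stage $n$ by $R_nr_n\xi$, and change the direction of each ray of stage $n$ by $r_n\xi$. Here the various $\xi$ are independent and uniform in the unit ball. The resulting graph is the *skeleton*. An edge of stage $n$ has the form $P+s\theta$, with $0\le s\le R_n$ or $s\ge0$.

**Step 3: the tree.** The vertices of $\mathcal T_0$ are the finite directed paths of the skeleton that start at $O_0$. We denote such a path by $(P,w)$, where $P$ is its endpoint and $w$ lists its plus/minus choices. If $P$ has stage $n$, we place $(P,w)$ at $P+\mu^na_w$.

Join each path by segments to its one-step extensions. For each ordinary ray at $P$, of direction $\theta$, attach to $(P,w)$ a ray of direction $\theta+\beta_na_w$. At $(Q_n,w)$ do the same with the plus or the minus ray, according to the sign $w_n$. This gives a four-valent tree.

Each edge of $\mathcal T_0$ lies over a skeleton edge. At stage $n$, points with the same parameter $s$ on the two edges are at distance at most
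$$C(\lambda\mu)^n\ \text{ for segments},\qquad C(\lambda\mu)^n+C2^{-100n}s/R\ \text{ for rays}. \tag{2.3}$$
For large $R$, all directions at stage $n$ are within $Cr_n$ of their values in the unperturbed skeleton.

**Step 4: separation.** Let $P+s\theta$ be a skeleton edge of stage $n$. Its *obstacles* are the skeleton edges of stage at most $n$ having no vertex in common with it, and the rays of $\mathcal T_0$ of stage less than $n/100$. We claim that with positive probability
$$|\det(P-P',\theta,\theta')|\ge c_0\,0.99^nR_n \tag{2.4}$$
for every skeleton edge and each of its obstacles $P'+s'\theta'$, where $c_0>0$ is independent of $R$.

The pair $(P,\theta)$ is independent of the obstacle. Given $P$, the vector $\theta$ is uniform in a ball of radius at least $r_n/3$. So (2.4) fails with conditional probability at most $Cc_0\,0.99^nR_n/(r_nd)$, where $d$ is the distance from $P$ to the line of the obstacle. The mean of $1/d$ is at most $C/(R_nr_n)$. The total probability of failure is therefore at most
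$$Cc_0\sum_n(n+2^{n/100})\,0.99^nr_n^{-2}.$$
The series converges because $0.99\cdot2^{1/100}<1$. This proves the claim for small $c_0$. Fix a realization satisfying (2.4).

Let $X,X'$ lie on edges of $\mathcal T_0$ with no common vertex, of stages $n\ge n'$. We show that
$$|X-X'|\ge c\big(\mu^n+\beta_n(s+s')\big), \tag{2.5}$$
where $s,s'$ are their parameters, each measured from an endpoint of its edge.

*Case 1: the two skeleton edges have no common vertex.* If $X'$ lies on a ray of stage $n'<n/100$, use this ray as the obstacle. Otherwise use the skeleton edge under $X'$. The matrix with columns $(P-P')/R_n,\theta,\theta'$ has bounded entries. Hence (2.3) and (2.4) give
$$|X-X'|\ge\big(c\,c_0\,0.99^n-C\,0.96^n/R\big)(R_n+s+s'),$$
with $c,C$ independent of $R$. For large $R$ this implies (2.5).

*Case 2: the two skeleton edges share a vertex $P$.* We may take $P$ of stage $n$. The two edges of $\mathcal T_0$ have endpoints $(P,w)\ne(P,w')$. Parametrizing from these endpoints,
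$$X-X'=b+s\theta-s'\theta',\qquad b=\mu^n(a_w-a_{w'})\in K.$$
If $\theta,\theta'$ are near different members of the quadruple at $P$, the first inequality of (2.1) gives (2.5). Otherwise write $X-X'=b'+(s-s')\theta'$ with $b'=b+s(\theta-\theta')$. There are three possibilities.

* Both edges lie over the same segment. Then $b'$ is $a_w-a_{w'}$ times a factor in $[\mu^n,\mu^{n+1}]$.
* Both lie over the same ray. Then $b'=(\mu^n+\beta_ns)(a_w-a_{w'})$.
* $P=Q_n$, one edge is an incoming segment, and the other lies over the ray of the opposite sign. We may assume $w_n=+1$ and $w'_n=-1$. Then $b\in K_n$ and $\theta-\theta'=\eta_n\mathbf e_n+O(r_n)\in K_n$. So $b'\in K_n$ and $|b'|\ge\mu^n$.

In the first and third situations, $\beta_n\min(s,s')\le1$. In all three, the second inequality of (2.1) gives (2.5).

Now $t(X),t(X')\le C(R_n+s+s')$. If $s+s'\le\beta_n^{-2}$, use the term $\mu^n$ in (2.5). Otherwise use $\beta_n(s+s')\ge(s+s')^{1/2}$. This gives the separation in (T3) for a small $\gamma$. The count of edges in (T3) holds because a path from the root meets at most four vertices per stage.

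**Step 5: forces and heights.** At a vertex of stage $n$, the four unit directions satisfy a linear relation with coefficients $1+O(\eta_n)$. Starting at the root, we can therefore define vectors $\tau^0_e$ along the edges of $\mathcal T_0$ that satisfy the balance law in (T2). Since $\sum\eta_n\le2\eta$, we can arrange $\frac23\le|\tau_e^0|\le\frac32$.

Put $I_e=w_02^{-n}$ on a segment of stage $n$ ending at $(P,w)$, and $I_e=0$ on rays. These numbers also satisfy the balance law. For a small $\epsilon>0$ set $\tau_e=(\epsilon I_e,\tau_e^0)$. Lift $\mathcal T_0$ to $\mathbb R\times\mathbb R^3$ so that each edge $e$ becomes parallel to $\tau_e$. Then (T1)–(T3) hold. On segments of stage $n$ we have $t\le C\Lambda^n$, so (T4) holds with $q=\log2/\log\Lambda$. ∎

## 3. Superpositions of bumps and their fluxes

Let $N=k+3$. After scaling, $f(u)=-u+g(u)$ with $g(0)=g'(0)=0$. We put $g=0$ on $(-\infty,0)$. Then $g'$ is locally $\alpha$-Hölder for some $\alpha\in(0,1]$.

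A *ground state* is a positive solution $U$ on $\mathbb R^N$ that tends to zero at infinity. By [GNN] and the radial ODE, it is radially decreasing about a point, which we take to be the origin, and
$$U(r)\sim c\,r^{-(N-1)/2}e^{-r},\qquad U'/U\to-1,\qquad U''/U\to1. \tag{3.1}$$
It is *nondegenerate* if the $H^1$-kernel of $\Delta+f'(U)$ is spanned by the $\partial_iU$. For $f=u^p-u$ with $1<p<\frac{N+2}{N-2}$, a nondegenerate ground state exists [Kw, NT].

Fix
$$\delta_0=\alpha^2/9,\qquad \sigma=1-\delta_0/100,\qquad M=3/\gamma.$$
Let $L$ be large. Constants are independent of $L$ unless stated otherwise. Fix a smooth radial $\zeta\ge0$ supported in $B_1$ with integral $1$. Write
$$U_z=U(\cdot-z),\qquad Z_z=(\zeta\nabla U)(\cdot-z),\qquad |\psi|_1=|\psi|+|\nabla\psi|.$$
A *configuration* is a nonempty set $S\subset\mathbb R^N$ whose points are at least $L-3$ apart. We put $W=\sum_{z\in S}U_z$ and $\rho=\operatorname{dist}(\cdot,S)$. Note that $|W|_1\le Ce^{-\sigma\rho}$.

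### 3.1 The reduction

**Lemma 5.** *There are $\epsilon_1,C>0$ such that the following holds for large $L$. Let $\|V-g'(W)\|_\infty\le\epsilon_1$, and let $\omega>0$ with $\log\omega$ Lipschitz with constant $\sigma'=(1+\sigma)/2$. Suppose $\psi$ is bounded and*
$$\Delta\psi-\psi+V\psi=h+\sum_{z\in S} c_z\cdot Z_z,\qquad |h|\le\omega,\qquad \Big|\int\psi Z_z\Big|\le\omega(z).$$
*Then $|\psi|_1\le C\omega$ and $|c_z|\le C\omega(z)$.*

*Proof.* Replacing $\omega$ by $\omega+\epsilon$ and letting $\epsilon\to0$ at the end, we may assume $A=\sup|\psi|/\omega<\infty$. Testing with $Z_z$ gives $|c_z|\le C(A+1)\omega(z)$. Interior estimates then give $|\psi|_1\le C(A+1)\omega$. It remains to bound $A$.

Suppose $A\to\infty$ along a sequence with $L\to\infty$ and $\epsilon_1\to0$. Translate so that $|\psi(0)|\ge A\omega(0)/2$, and divide by $A\omega(0)$. A subsequence converges to a nonzero $\psi$ with $|\psi|\le e^{\sigma'|X|}$. Either $\Delta\psi=\psi$, or, after a translation,
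$$\Delta\psi+f'(U)\psi=c\cdot Z_0,\qquad \int\psi Z_0=0.$$
Since $\sigma'<1$, we may test with $\nabla U$ and with the Green function $G$ of $1-\Delta$. In the first case this gives $\psi=0$. In the second it gives $c=0$ and $\psi=G*(g'(U)\psi)$. Iterating this identity shows that $\psi$ decays exponentially. Nondegeneracy and orthogonality then give $\psi=0$. Both cases are contradictory. ∎

For $V=g'(W)$ and bounded $h$, the linear problem with the constraints $\int\psi Z_z=0$ has a unique bounded solution. For finite $S$ and compactly supported $h$, this follows from Lemma 5 and the Fredholm alternative. The general case follows by exhaustion.

**Lemma 6.** *For each configuration there is a function $u_S=W+\phi$, depending equivariantly on $S$ under isometries, such that*
$$\Delta u_S+f(u_S)=\sum_{z\in S} c_z\cdot Z_z,\qquad |\phi|_1\le Ce^{-\alpha L/3}e^{-\sigma\rho}. \tag{3.2}$$
*Let $\tilde S$ be a second configuration, $a\in\mathbb R^N$ and $D>0$. Suppose that each point $z$ of either set satisfies*
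$$\min\{1,\operatorname{dist}(z,\text{the other set})\}\le D(1+|z-a|)^M. \tag{3.3}$$
*Put $\rho_*=\min(\rho,\tilde\rho)$ and $\omega=e^{-\sigma\rho_*}(L+|X-a|)^M$. Then*
$$|W-\tilde W|_1\le CD\omega,\qquad |\phi-\tilde\phi|_1\le CDe^{-\delta_0L}\omega. \tag{3.4}$$

*Proof.* We use the inequality
$$e^{-\alpha\sigma\rho-r}\le e^{-\sigma\rho-\alpha r}\qquad(r\ge\rho). \tag{3.5}$$
If $z_0$ is a point of $S$ nearest to $X$, then
$$\Big|g(W)-\sum g(U_z)\Big|\le CW^\alpha\sum_{z\ne z_0}U_z\le Ce^{-\alpha L/3}e^{-\sigma\rho}.$$
On functions with $|\phi|\le\epsilon$, the remainder $g(W+\phi)-g(W)-g'(W)\phi$ is pointwise Lipschitz in $\phi$ with constant $C\epsilon^\alpha$. Lemma 5 with weight $e^{-\sigma\rho}$ and the contraction principle give a unique small $\phi$ satisfying (3.2) and $\int\phi Z_z=0$. They also give $|c_z|\le Ce^{-\alpha L/3}$. Uniqueness implies equivariance.

To prove (3.4), pair $z\in S$ with $\tilde z\in\tilde S$ when $|z-\tilde z|<L/4$. The pairs and the unpaired points form *groups*, indexed by $l$, which are at least $L/4$ apart. Let $A_l$ and $\tilde A_l$ be the two bumps of group $l$, one of them being zero for an unpaired point. By (3.3),
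$$|A_l-\tilde A_l|_1\le CD(L+|X-a|)^M\sum_{z\text{ in group }l}(1+|X-z|)^Me^{-|X-z|}. \tag{3.6}$$
Summing over $l$ gives the first bound in (3.4).

The difference $\psi=\phi-\tilde\phi$ solves the equation of Lemma 5 with $V=\int_0^1g'(W+\tilde\phi+t\psi)\,dt$ and $h=h_1+h_2$. Here
$$h_1=-\int_0^1\sum_l\big[g'(W^t+\tilde\phi)-g'(A_l^t)\big](A_l-\tilde A_l)\,dt,$$
where $A_l^t=tA_l+(1-t)\tilde A_l$ and $W^t=\sum_l A_l^t$. The term $h_2$ is the sum of $\tilde c_{\tilde z}\cdot(Z_z-Z_{\tilde z})$ over the pairs and of $-\tilde c_{\tilde z}\cdot Z_{\tilde z}$ over the unpaired $\tilde z$.

Within distance $L/8$ of group $l$, the bracket in $h_1$ is $O(e^{-\alpha^2L/9})$ by Hölder continuity. Elsewhere it is $O(e^{-\alpha\sigma\rho_*})$. So (3.5) and (3.6) give $|h_1|\le CDe^{-\delta_0L}\omega$. The same bound holds for $h_2$ by (3.3). Since $\int\tilde\phi Z_{\tilde z}=0$, (3.3) also gives $|\int\psi Z_z|\le CDe^{-\delta_0L}\omega(z)$. For large $L$, $\log\omega$ is $\sigma'$-Lipschitz, and Lemma 5 finishes the proof. ∎

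### 3.2 Fluxes

The stress tensor
$$T(u)=\Big(\tfrac12|\nabla u|^2-\int_0^uf\Big)I-\nabla u\otimes\nabla u$$
satisfies $\operatorname{div}T(u)=-(\Delta u+f(u))\nabla u$. It is a $C^2$ function of $(u,\nabla u)$ that vanishes to second order at $0$.

For $z\in S$, let $\chi_z$ be the convolution of $\zeta$ with the indicator function of the Voronoi cell of $z$. These functions form a partition of unity.

A *cut* $\mathcal S$ is a partition $S=S^-\sqcup S^+$ of a configuration, with points $a\in S^-$ and $b\in S^+$, such that $|a-b|\le L+3$ and every other pair $(z^-,z^+)\in S^-\times S^+$ satisfies
$$|z^+-z^-|\ge1.2L,\qquad |z^+-a|\le|z^+-z^-|^M. \tag{3.7}$$
Put $\chi=\sum_{z\in S^+}\chi_z$. Let $\chi^0$ be the corresponding function for the two-point cut $(\{a\},\{b\})$, and let $u^0=U_a+U_b$. Define the *flux*, its leading term, and the error by
$$\mathcal F(\mathcal S)=\int T(u_S)\nabla\chi,\qquad \mathcal F_0(b-a)=\int T(u^0)\nabla\chi^0,\qquad E(\mathcal S)=\mathcal F(\mathcal S)-\mathcal F_0(b-a).$$

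**Lemma 7.** *We have $\mathcal F_0(d)=\Psi(|d|)\,d/|d|$, where $\Psi(r)\sim c\,r^{-(N-1)/2}e^{-r}$ and $\Psi'(r)\sim-\Psi(r)$ as $r\to\infty$.*

*Proof.* The form of $\mathcal F_0$ follows from rotational symmetry. Take $a=(-r/2,0)$ and $b=(r/2,0)$, and write $X=(s,\sqrt r\,Y)$. Then $\Psi(r)=\int\bar\zeta(s)T_{11}(u^0)\,dX$, where $\bar\zeta$ is a fixed probability density on $[-1,1]$. By (3.1),
$$U_a/U(r/2)\to e^{-s-|Y|^2},\qquad U_b/U(r/2)\to e^{s-|Y|^2}.$$
These quotients, and those of the first two derivatives, are bounded by $Ce^{-c|Y|}$. To leading order, $\partial_s$ acts on $U_a$ and $U_b$ as $-1$ and $+1$, transversal derivatives act as $0$, and $\partial_r$ at fixed $X$ acts as $-\frac12$. Hence
$$T_{11}/U(r/2)^2\to2e^{-2|Y|^2},\qquad \partial_rT_{11}/U(r/2)^2\to-2e^{-2|Y|^2}.$$
Dominated convergence gives the claim. ∎

**Lemma 8.** *There is $\delta>0$ such that, for large $L$, every cut satisfies $|E(\mathcal S)|\le e^{-(1+\delta)L}$. If $\tilde{\mathcal S}$ is a second cut and (3.3) holds both for $(S^+,\tilde S^+)$ and for $(S^-,\tilde S^-)$, then*
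$$|E(\mathcal S)-E(\tilde{\mathcal S})|\le De^{-(1+\delta)L}.$$

*Proof.* Write $u=u_S$, $\rho^\pm=\operatorname{dist}(\cdot,S^\pm)$, $o=(a+b)/2$ and $B=B_{L/8}(o)$. The gradient $\nabla\chi$ is bounded and supported in $\mathcal I=\{|\rho^+-\rho^-|\le2\}$.

*Outside $B$.* For $X\in\mathcal I$, the nearest points $z^\pm\in S^\pm$ lie within $\rho+2$ of $X$. By (3.7), $|X-a|\le C\rho^M$. If moreover $\rho<0.51L$, then $(z^-,z^+)=(a,b)$, and the parallelogram law gives $|X-o|\le0.11L$. So $\rho\geq 0.51L$ on $\mathcal I\setminus B$, and for each fixed $j$,
$$\int_{\mathcal I\setminus B}\rho^je^{-2\sigma\rho}\le C_je^{-1.01L}. \tag{3.8}$$
Since $|T(u)|\le Ce^{-2\sigma\rho}$, this bounds the part of $\mathcal F$ outside $B$. The same argument applies to $\mathcal F_0$.

*Inside $B$.* By the parallelogram law, the points of $S\setminus\{a,b\}$ are at distance at least $0.73L$ from $B$. So $\chi=\chi^0$ in $B$. At points of $B$ within distance $2$ of the bisector of $a$ and $b$, (3.2) gives
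$$|u^0|_1\le Ce^{-L/2},\qquad |u-u^0|_1\le Ce^{-(1+\delta_0)L/2}. \tag{3.9}$$
Thus $B$ contributes at most $CL^Ne^{-(1+\delta_0/2)L}$ to $E$. This proves the first claim.

If $D\ge L^{-3M}$, the second claim follows from the first after decreasing $\delta$. Assume $D<L^{-3M}$. Then (3.3) and (3.7) give $|a-\tilde a|+|b-\tilde b|\le CL^MD$.

*The difference inside $B$.* Here $|\nabla\chi-\nabla\tilde\chi|\le L^CD$. We apply (3.4) to $\phi-\tilde\phi$ and to the sums of the remaining bumps. On the set where (3.9) holds, this gives
$$|u^0-\tilde u^0|_1\le L^CDe^{-L/2},\qquad |(u-u^0)-(\tilde u-\tilde u^0)|_1\le L^CDe^{-(1+\delta_0)L/2}.$$
Since $T$ is $C^2$ and vanishes to second order,
$$|T(u)-T(u^0)-T(\tilde u)+T(\tilde u^0)|\le L^CDe^{-(1+\delta_0/2)L}$$
there. So $B$ contributes at most $L^CDe^{-(1+\delta_0/2)L}$ to the difference of the errors.

*The difference outside $B$.* Exchanging the two cuts if necessary, it suffices to consider points $X\in\mathcal I$ such that $X\notin\tilde{\mathcal I}$ or $\rho\le\tilde\rho$. We claim that at such points
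$$|T(u)\nabla\chi-T(\tilde u)\nabla\tilde\chi|\le CD\rho^Ce^{-2\sigma\rho}. \tag{3.10}$$
For $|z-X|\le\rho+10$, the right side of (3.3) is at most $\epsilon=CD\rho^{M^2}$. If $\epsilon\ge\frac12$, then (3.10) follows by bounding the two terms separately.

If $\epsilon<\frac12$, then $|\rho^\pm-\tilde\rho^\pm|\le\epsilon$ on $B_1(X)$. In this ball, the sets $\{\rho^+<\rho^-\}$ and $\{\tilde\rho^+<\tilde\rho^-\}$ differ only where $|\rho^+-\rho^-|\le2\epsilon$. That region is covered by at most $C\rho^{2N}$ slabs of width $C\rho\epsilon$ around bisectors. So $|\nabla\chi-\nabla\tilde\chi|\le CD\rho^C$. Also $|u-\tilde u|_1\le CD\rho^Ce^{-\sigma\rho}$ by (3.4). This proves (3.10).

The same argument applies to $\mathcal F_0$. Integrating with (3.8) completes the proof. ∎

## 4. Proof of Theorem 1

It suffices to treat $m=3$, since the solution can be extended as a constant in further variables. Regard $\mathcal T$ as a subset of $\mathbb R^k\times\mathbb R^3$, with height $x_1$.

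**Step 1: straight chains.** For $\ell=|d|\in[L-1,L+1]$, cut the chain $\mathbb Zd$ between $0$ and $d$. By symmetry its flux is $\Phi(\ell)\,d/\ell$. By Lemmas 7 and 8, $\Phi$ is continuous and $\Phi(\ell)=(e^{L-\ell}+o(1))\Psi(L)$.

So for each edge $e$ there is a vector $d_e^*$, in the direction of $\tau_e$ and of length $\ell_e\in[L-1,L+1]$, whose chain has flux $\Psi(L)\tau_e$. If $E_e^*$ is the error of that cut, then
$$\mathcal F_0(d_e^*)+E_e^*=\Psi(L)\tau_e. \tag{4.1}$$

**Step 2: the configurations.** Divide each segment $e$ into $\lceil L^2|e|/\ell_e\rceil$ equal *links*, and each ray into links of length $\ell_e/L^2$. Every link has length between $1/(2L)$ and $2/L$. The endpoints $X_i$ of the links are the *nodes*, and $t_i=t(X_i)$.

We index a link by its terminal node $i$. Let $e(i)$ be its edge. Let $n_i-1$ be the number of links between it and the nearest endpoint of $e(i)$. Define
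$$\mathcal D=\big\{(d_i):\ |d_i-d^*_{e(i)}|\le n_i^{-2},\quad |x(d_i)|\le L^2t_i^{-q}\big\}.$$
This set is convex, compact in the product topology, and nonempty by (T4). For $d\in\mathcal D$, let $z_i$ be the sum of the link vectors along the path from the root to $i$, and put $S=\{z_i\}$.

Call two nodes *near* if they lie on the same edge or on two edges with a common vertex. By (T1), near nodes that are $j$ links apart satisfy
$$|y(z_i)-y(z_{i'})|\ge\tfrac23Lj. \tag{4.2}$$
Each edge contributes $O(L)$ to $z_i-L^2X_i$, because $\sum n^{-2}<\infty$. Hence $|z_i-L^2X_i|\le CL(1+\log t_i)$. By (T3), nodes that are not near satisfy
$$|y(z_i)-y(z_{i'})|\ge cL^2\max(t_i,t_{i'})^\gamma. \tag{4.3}$$
Thus $S$ is a configuration.

Removing link $i$ splits $S$ into the set $S^+$ of $z_i$ and its descendants, and the rest $S^-$. Put $b=z_i$ and $a=z_i-d_i$. This is a cut. Indeed, for near pairs, (4.2) gives $|z^+-a|\le2|z^+-z^-|$. For the other pairs, $z^+=z_{i'}$ satisfies $|z^+-a|\le CL^2t_{i'}$, and (4.3) applies.

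Let $E_i(d)$ be the error of this cut. By (4.2) and (4.3), only finitely many nodes can come within a given distance of $a$, uniformly on $\mathcal D$. So $E_i$ is continuous on $\mathcal D$ by Lemma 8.

**Step 3: two estimates.** We claim that
$$|E_i-E^*_{e(i)}|\le Ce^{-(1+\delta)L}n_i^{-2},\qquad |x(E_i)|\le CL^2e^{-(1+\delta)L}t_i^{-q}. \tag{4.4}$$

For the first, compare $S$ with the chain $a+\mathbb Zd^*_{e(i)}$. Corresponding points $j<n_i/2$ links from $a$ differ by at most $Cjn_i^{-2}$. All other points of either set satisfy $|z-a|^M\ge n_i^2$, by (4.2), (4.3) and $n_i\le CLt_i$. So Lemma 8 applies with $D=Cn_i^{-2}$.

For the second, compare $S$ with its image under $x\mapsto2x(a)-x$. This map reverses $x(E_i)$ and moves a point $z$ by $2|x(z)-x(a)|$. Suppose $z$ is near $a$ and $j\geq1$ links away. Then $t\ge ct_i/j$ along the connecting path, so
$$|x(z)-x(a)|\le CL^2j^{1+q}t_i^{-q}\le CL^2t_i^{-q}|z-a|^M.$$
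All other points satisfy $|z-a|^M\ge t_i^q$ by (4.3). So Lemma 8 applies with $D=CL^2t_i^{-q}$.

**Step 4: prescribing all fluxes.** By Lemma 7, $\mathcal F_0$ maps the shell $L-3\le|d|\le L+3$ diffeomorphically onto a shell containing $\{\Psi(L)/10\le|F|\le10\Psi(L)\}$. The derivative of the inverse is at most $CL/\Psi(L)\le L^Ce^L$. Define
$$\hat d_i=\mathcal F_0^{-1}\big(\Psi(L)\tau_{e(i)}-E_i(d)\big).$$
By (4.1) and (4.4),
$$|\hat d_i-d^*_{e(i)}|\le L^Ce^{-\delta L}n_i^{-2}\le n_i^{-2}.$$
The vector $\hat d_i$ is parallel to $\mathcal F_0(\hat d_i)$. So (T4) and (4.4) give
$$|x(\hat d_i)|\le CL\big(|x(\tau_{e(i)})|+|x(E_i)|/\Psi(L)\big)\le CLt_i^{-q}\le L^2t_i^{-q}.$$
Thus $d\mapsto\hat d$ maps $\mathcal D$ continuously into itself. By the Schauder–Tychonoff theorem it has a fixed point. For the corresponding function $u=u_S$, the flux through every link $i$ is exactly $\Psi(L)\tau_{e(i)}$.

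**Step 5: conclusion.** For $z\in S$, the function $\chi_z$ is the cutoff $\chi$ of the incoming link minus those of the outgoing links. At the root the first term is replaced by $1$. By (T2) and an integration by parts,
$$0=\int T(u)\nabla\chi_z=\int(c_z\cdot Z_z)\nabla u.$$
The matrix $\int\nabla u\otimes Z_z$ equals $cI+o(1)$ with $c>0$. So all $c_z$ vanish, and $\Delta u+f(u)=0$.

The bounded function $u_-=\max(-u,0)$ satisfies $\Delta u_-\ge u_-$, so it vanishes. By the strong maximum principle, $u>0$.

Since $q>1$,
$$\sup_i|x(z_i)|\le L^2\sum_{j\ge1}\Big(1+\frac j{2L}\Big)^{-q}<\infty.$$
Together with $u\le Ce^{-\sigma\rho}$, this shows that $u$ decays exponentially in $x$, uniformly in $y$.

Suppose $u$ were symmetric about a hyperplane $\Pi=\{x_1=\mathrm{const}\}$. Since $u=W+o(1)$ uniformly, the mirror image of each $z_i$ would lie within $O(1)$ of some $z_{i'}$. By (4.2) and (4.3), $i'=i$. So all $z_i$ would lie within $O(1)$ of $\Pi$. But $|x_1(d_i)|\ge cL$ on an edge with $x(\tau_e)\ne0$. This is a contradiction for large $L$. ∎

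## 5. The midpoint inequality

This section is independent of Sections 2–4. Points are written $(s,\xi)\in\mathbb R\times G$, where $G\subset\mathbb R^n$ is a product of open intervals.

Let $\psi\in C^2(\mathbb R\times G)$ satisfy $\nabla\psi\ne0$ on $\Sigma=\{\psi=0\}$. Assume that $\{\psi\ge0\}$ is compact over each compact subset of $G$.

Let $A$ be smooth and positively $1$-homogeneous on an open cone $\Gamma$ that contains $-\nabla\psi|_\Sigma$. Assume that $\Gamma$ and $A$ are invariant under reflection of the first coordinate, and that
$$\nabla A(P)\cdot P'\le A(P')=\nabla A(P')\cdot P'\qquad(P,P'\in\Gamma). \tag{5.1}$$
Put $V=\nabla A(-\nabla\psi)$, and let $V'$ be its $\xi$-component.

By Sard's theorem, almost every $\xi$ is a regular value of the projection $\Sigma\to G$. The regular values form an open set. Over it, the fibre $\{s:\psi(s,\xi)>0\}$ is a finite union of intervals $(a_i,b_i)$ whose endpoints are locally $C^2$ functions of $\xi$. Define
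$$h_i=\frac{a_i+b_i}2,\qquad J_i=V'(b_i,\xi)-V'(a_i,\xi),\qquad e_i=-J_i\cdot\nabla h_i.$$
With $P=(1,-\nabla b_i)$ and $P'=(1,\nabla a_i)$, (5.1) gives
$$2e_i=(\nabla A(P)-\nabla A(P'))\cdot(P-P')\ge0. \tag{5.2}$$

**Lemma 9.** *Suppose $\operatorname{div}V=H(\xi)$ on $\Sigma$, where $H$ is continuous and independent of $s$. Then for all $0\le\varphi\in C_c^1(G)$,*
$$\int_G\varphi\sum_ie_i\le\int_G\nabla\varphi\cdot\sum_ih_iJ_i.$$

*Proof.* Put $Q=\sum h_iJ_i$. Homogeneity gives $\partial_sV\cdot\nabla\psi=0$. Hence $\operatorname{div}_\xi[V'(g(\xi),\xi)]=\operatorname{div}V$ on any graph $s=g(\xi)$ contained in $\Sigma$. So at regular values,
$$\operatorname{div}Q=-\sum e_i+\mathcal R,\qquad \mathcal R=\sum h_i\big(\operatorname{div}V(b_i,\xi)-\operatorname{div}V(a_i,\xi)\big).$$

Choose a compact box $G_0\subset G$ containing $\operatorname{supp}\varphi$ in its interior, and $R$ such that $\psi<0$ over $G_0$ for $|s|\ge R$. We work in $[-R,R]\times G_0$.

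**Polynomial $\psi$.** Without assuming any equation for $\operatorname{div}V$, we first show that
$$\int\varphi\sum e_i\le\int\nabla\varphi\cdot Q+\int\varphi\,\mathcal R. \tag{5.3}$$
By cylindrical decomposition [BCR], $G_0$ is a finite union of smooth semialgebraic cells, over each of which the zeros of $\psi(\cdot,\xi)$ are finitely many smooth functions.

These bounded semialgebraic functions have bounded variation, since on lines they have a uniformly bounded number of monotone pieces. So $Q$ has bounded variation, and it is smooth on the open cells. Its distributional divergence is therefore the pointwise divergence plus the jumps across the $(n-1)$-dimensional cells. It suffices to show that these jumps are nonpositive.

Let $\xi_0$ be a generic point of such a cell $Y$, and let $\mathbf n$ be a unit normal there. Put $Q_\pm=\lim_{t\downarrow0}Q(\xi_0\pm t\mathbf n)$. Let $Q_0$ be the sum $\sum h_iJ_i$ formed with the intervals of the fibre over $\xi_0$ itself.

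As $t\downarrow0$, an interval of the fibre over $\xi_0+t\mathbf n$ may shrink to a point. It then contributes nothing to $Q_+$. Otherwise it tends to an interval $[a,b]$ made of consecutive intervals of the fibre over $\xi_0$, joined at zeros of $\psi$. Each interval over $\xi_0$ occurs in exactly one such limit. A limit consisting of a single interval contributes equally to $Q_+$ and $Q_0$.

At a joining point $g$ we have $\psi_s=0$. Differentiating the corresponding root along $Y$ shows that $\nabla\psi$ is a multiple of $(0,\mathbf n)$. The multiple is positive, because $\psi(g,\xi_0+t\mathbf n)>0$. So $V$ takes the same value $V_*=\nabla A(0,-\mathbf n)$ at all joining points.

Let $h=(a+b)/2$, and let $h_{\rm first}\le h\le h_{\rm last}$ be the midpoints of the first and last pieces of $[a,b]$. The contribution of $[a,b]$ to $Q_+-Q_0$ is
$$(h-h_{\rm first})\big(V_*'-V'(a,\xi_0)\big)+(h_{\rm last}-h)\big(V_*'-V'(b,\xi_0)\big).$$
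By (5.1) with $P'=(0,-\mathbf n)$, its product with $\mathbf n$ is nonpositive. Thus $(Q_+-Q_0)\cdot\mathbf n\le0$. Reversing $\mathbf n$ gives $(Q_0-Q_-)\cdot\mathbf n\le0$. So $(Q_+-Q_-)\cdot\mathbf n\le0$, which proves (5.3).

**General $\psi$.** Take polynomials $\psi_j\to\psi$ in $C^2([-R,R]\times G_0)$. Let $N_j(\xi)$ and $N(\xi)$ count the zeros over $\xi$. At each regular value for $\psi$, the zeros and their gradients converge, so $N_j\to N$ almost everywhere.

By the area formula, $\int\varphi_1N=\int_\Sigma\varphi_1|\psi_s|/|\nabla\psi|$ for each continuous cutoff $\varphi_1(\xi)$, and likewise for $\psi_j$. The surface integrals converge. Hence $N_j\to N$ in $L^1_{\rm loc}$.

Now $|Q_j|\le CN_j$, so $Q_j\to Q$ in $L^1_{\rm loc}$. Also $|\mathcal R_j|\le o(1)N_j$, because $\operatorname{div}V_j-H\to0$ uniformly on $\{\psi_j=0\}$. We pass to the limit in (5.3), using Fatou's lemma on the left. ∎

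## 6. Proof of Theorem 2

Since $f(u)/u$ is bounded, the Harnack inequality and interior estimates give $|\nabla u|\le Cu$. By decay, $u$ has at most one hyperplane of symmetry perpendicular to each direction of $\mathbb R^k$.

**Step 1: the tails.** Choose $R_0$ such that $u<\varepsilon_0$ for $|x|\ge R_0$. Let $\theta\in\mathbb R^k$ be a unit vector and $\lambda\ge R_0$. Let $u^*$ be the reflection of $u$ in $\{x\cdot\theta=\lambda\}$.

By (1.2), $(u-u^*)_+$ is bounded and subharmonic in the half-space $x\cdot\theta>\lambda$, and it vanishes on the boundary. So $u\le u^*$ there. By the strong maximum principle, the inequality is strict unless $u\equiv u^*$. This has two consequences.

* **(a)** The midpoints $(a+b)/2$ of all pairs $a<b$ at which $u$ takes equal values on a line parallel to the $x_1$-axis form a bounded set.
* **(b)** $\partial_\theta u\le0$ wherever $x\cdot\theta\ge R_0$. Hence $|\nabla_xu|\le-2\partial_ru$ for $r=|x|\ge2R_0$.

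We also have $|\nabla u|\le Cr^{1-k}$ for $r\geq 2R_0$. For $k=1$ this is clear. For $k\ge2$, first note that $u\le Cr^{2-k}$. This is trivial for $k=2$, and for $k\geq3$ it follows from the maximum principle, as $u$ is subharmonic for $r>R_0$.

Next, reflect $u$ in any hyperplane through a point $X$ with $r\geq 2R_0$. By (1.2), $|u-u^*|$ is subharmonic in a half-ball of radius $r/2$ centred at $X$, and it vanishes on the flat part. A harmonic barrier gives $|\nabla u(X)|\le Cr^{-1}\sup_{B_{r/2}(X)}u$, which is the stated bound.

Combining this bound with (b), we obtain, uniformly in $y$,
$$\int_{\mathbb R^k}|\nabla_xu|^2dx\le C+C\int_{S^{k-1}}\int_{2R_0}^\infty(-\partial_ru)\,dr\,d\theta\le C. \tag{6.1}$$

**Step 2: the midpoints are locally constant.** Put $s=x_1$, $\xi'=(x_2,\dots,x_k,y)$ and $\xi=(\xi',\ell)$ with $\ell>0$. We apply Lemma 9 to $\psi=u(s,\xi')-\ell$, with the convex function
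$$A(P,P_\ell)=\frac{|P|^2}{2P_\ell},\qquad P\in\mathbb R^{k+m},\quad P_\ell>0.$$
Then $V=(-\nabla u,-\frac12|\nabla u|^2)$, and $\operatorname{div}V=f(\ell)$ on $\Sigma$.

For an interval of a regular fibre, write $\nabla u=(\alpha_i,p_i)$ at $a_i$ and $\nabla u=(-\beta_i,q_i)$ at $b_i$, where $\alpha_i,\beta_i>0$. Formula (5.2) becomes
$$e_i=\frac14\Big(\frac1{\alpha_i}+\frac1{\beta_i}\Big)\kappa_i^2,\qquad \kappa_i^2=(\alpha_i-\beta_i)^2+|p_i-q_i|^2.$$
The $\xi'$-component of $J_i$ has modulus at most $\kappa_i$. Its $\ell$-component has modulus at most $C\ell\kappa_i$, since $|\nabla u|\le Cu$.

Let $\eta\in C_c^1(\mathbb R^m)$. Let $\vartheta(\ell)$ rise from $0$ to $1$ on $[\epsilon,2\epsilon]$, with $|\vartheta'|\le2/\epsilon$. We may take $\varphi=\eta(y)^2\vartheta(\ell)^2$, since on its support the fibres are empty outside a compact set. By (a), Lemma 9 and the Cauchy–Schwarz inequality,
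$$\int\varphi\sum e_i\le C\int\big(|\nabla\eta|^2+\eta^21_{\ell<2\epsilon}\big)\sum\alpha_i\,d\ell\,d\xi'\le C\int\big(|\nabla\eta|^2+\eta^21_{u<2\epsilon}\big)u_s^2\,dx\,dy.$$
The last step is the change of variables $\ell=u(s,\xi')$. Letting $\epsilon\to0$ and using (6.1),
$$\int\eta^2\sum e_i\le C\int_{\mathbb R^m}|\nabla\eta|^2dy.$$
For $m\le2$ there are cutoffs $\eta\to1$ for which the right side tends to zero. So all $\kappa_i$ vanish on the regular set. Since $\nabla a_i=(-p_i,1)/\alpha_i$ and $\nabla b_i=-(-q_i,1)/\beta_i$, we get $\nabla h_i=0$.

**Step 3: conclusion.** Locally $h_i$ is a constant $h$, and the points $(a_i(\xi',\ell),\xi')$ fill an open set. On this set $u(2h-s,\xi')=u(s,\xi')$. The difference of the two sides solves a linear equation $\Delta w+b\,w=0$ with $b$ bounded. By unique continuation it vanishes everywhere.

The hyperplane of symmetry is unique, so all intervals of all regular fibres have the same midpoint $h$. Hence $u$ is nonincreasing in $s$ for $s>h$. The strong maximum principle gives $u_s<0$ there.

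The same holds in every direction of $\mathbb R^k$. Each of these hyperplanes contains every maximum point $x_0$ of $u(\cdot,0)$. So $u$ is radial and strictly decreasing about $x_0$. ∎

## 7. Proof of Theorem 3

Use coordinates $(s,y)\in\mathbb R\times\mathbb R^2$ in which $s$ is bounded on $\Sigma$, and put $r=|y|$. Let $\Omega$ be the mean convex side of $\Sigma$. Let $\nu=(\nu_s,\nu_y)$ be its outer normal, and let $H=\operatorname{div}_\Sigma\nu>0$.

The domain $\Omega$ lies in the slab. Otherwise it would contain a half-space, and hence a ball of radius greater than $2/H$. Moving this ball until it first touches $\Sigma$ would contradict the value of the mean curvature.

**Area growth.** For vector fields $Y$ with bounded support in the slab,
$$\int_\Sigma\operatorname{div}_\Sigma Y=H\int_\Omega\operatorname{div}Y. \tag{7.1}$$
For large $R$, let $\chi$ rise from $0$ to $1$ on $[0,1]$, equal $1$ on $[1,\log R]$, and fall linearly to $0$ on $[\log R,\log R+1]$.

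Following [CKMR], consider $v=\log r-s^2$. Since $\log r$ is harmonic,
$$|\operatorname{tr}_\Sigma D^2\log r|\le|\nu_y|^2/r^2,\qquad \operatorname{tr}_\Sigma D^2v\le-|\nu_y|^2\quad(r\ge1).$$
Taking $Y=\chi(v)\nabla v$ in (7.1) gives
$$\int_{\Sigma\cap\{r<R\}}|\nu_y|^2\le CR^2.$$
Now take $Y=\chi(\log r)\nabla\log r$. The right side of (7.1) is then bounded, and $|\nabla_\Sigma r|^2\ge1-|\nu_y|^2$. Therefore
$$\int_{\Sigma\cap\{R<r<eR\}}r^{-2}\le C+C\int_{\Sigma\cap\{1<r<eR\}}\frac{|\nu_y|^2}{r^2}\le C\log R. \tag{7.2}$$

Let $\eta_n$ be piecewise linear in $\log r$ and decrease from $1$ to $0$, dropping by an amount proportional to $1/j$ on $j\le\log r\le j+1$, for $1\le j\le n$. By (7.2),
$$\int_\Sigma|\nabla\eta_n|^2\le C\Big(\sum_{j\le n}\frac1j\Big)^{-1}\longrightarrow0.$$

**Symmetry.** Apply Lemma 9 to a smooth defining function of $\Omega$, with $A(P)=|P|$, so that $V=\nu$ on $\Sigma$. The Hessian of $\sqrt{1+|p|^2}$ lies between $0$ and $I$. So (5.2) gives $e_i\ge\frac12|J_i|^2$, and the midpoints $h_i$ are bounded.

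Taking $\varphi=\eta_n^2$, which is allowed by approximation, the Cauchy–Schwarz inequality and the area formula give
$$\int_{\mathbb R^2}\eta_n^2\sum|J_i|^2\le C\int_\Sigma|\nabla\eta_n|^2\longrightarrow0.$$
Thus $J_i=0$, which means $\nabla a_i=-\nabla b_i$. So each midpoint is locally a constant $h$, and reflection in $\{s=h\}$ maps an open piece of $\Sigma$ into $\Sigma$. Since $\Sigma$ is connected, properly embedded and real analytic, the reflection preserves $\Sigma$.

A surface in a slab has at most one such plane. So every nonempty regular fibre is a single interval centred at $h$, and $\nu_s\ge0$ on $\Sigma\cap\{s>h\}$.

By the Jacobi equation, $\nu_s$ is superharmonic there. It cannot vanish on an open set, since it would then vanish identically and $\Sigma$ would contain lines crossing the slab. So $\nu_s>0$ on $\Sigma\cap\{s>h\}$. Above height $h$, a vertical line can therefore only exit $\Omega$, and it meets $\Sigma$ at most once. ∎
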